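\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem*{conj}{Conjecture}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\bl}{bl}
\DeclareMathOperator{\cod}{cod}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
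\newcommand{\fm}{\mathfrak m}
\newcommand{\bN}{\mathbf N}
\newcommand{\bC}{\mathbf C}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bO}{\mathbf O}
\newcommand{\bS}{\mathsf S}
\newcommand{\nor}{\trianglelefteq}
\newcommand{\step}[1]{\medskip\noindent{\em #1}}

\begin{document}

\title[Alperin--McKay with local Schur indices]{A Reduction Theorem for the Alperin--McKay Conjecture with Local Schur Indices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Turull's form of the Alperin--McKay conjecture asks for a bijection of height zero characters that respects blocks, $p$-adic Galois action, $p$-adic Schur indices and degree congruences. We reduce it to a condition on simple groups. The known reductions of the Galois--McKay and Alperin--McKay--Navarro conjectures are recovered by changing the ground field. We also prove Turull's conjecture for all finite groups whose composition factors have cyclic Sylow $p$-subgroups.
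\end{abstract}

\maketitle

\section*{Introduction}

Let $p$ be a prime. McKay's conjecture, now a theorem of M.~Cabanes and B.~Sp\"ath \cite{CS}, says that a finite group and a Sylow $p$-normalizer have equally many irreducible characters of $p'$-degree. It has been refined by congruences for the degrees \cite{IN}, by the action of Galois automorphisms \cite{Nav04}, and by $p$-adic Schur indices \cite{T08a}. The following statement of A.~Turull (see \cite{T13}) combines these refinements with blocks. We write $\Irr_0(G|D)$ for the set of height zero characters in the $p$-blocks of $G$ with defect group $D$, and $r(\chi)$ for the $p'$-part of $|G|/\chi(1)$.

\begin{conj}[Turull]
For every finite group $G$ and every $p$-subgroup $D$ of $G$ there is a bijection
$$\Omega\colon \Irr_0(G|D)\rightarrow\Irr_0(\bN_G(D)|D)$$
such that, for all $\chi$,
\begin{enumerate}
\item[(a)] the blocks of $\chi$ and $\Omega(\chi)$ are Brauer correspondents;
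\item[(b)] $\Omega(\chi^\sigma)=\Omega(\chi)^\sigma$ for all $\sigma\in\Gal(\overline\Q_p/\Q_p)$;
\item[(c)] $\chi$ and $\Omega(\chi)$ have the same Schur index over $\Q_p$;
\item[(d)] $r(\chi)\equiv\pm r(\Omega(\chi))\pmod p$.
\end{enumerate}
\end{conj}

Part (b) for a Sylow subgroup $D$ is the Galois--McKay conjecture, and (a) together with (b) is the Alperin--McKay--Navarro conjecture. Turull proved the whole statement for $p$-solvable groups in \cite{T13}. For blocks with cyclic defect groups it follows from the derived equivalences of \cite{KL}. The Galois--McKay conjecture is known for $p=2$ \cite{RSF}.

\medskip

Several parts of the conjecture have been reduced to simple groups. Sp\"ath treated (a) and (d) in \cite{Sp}. G.~Navarro, Sp\"ath and C.~Vallejo reduced the Galois--McKay conjecture in \cite{NSV}, by means of $\cH$-triples. Recently S.~Chen extended this to (a) and (b) for arbitrary $D$ \cite{Ch1,Ch2,Ch3}. None of these results covers (c), and $\cH$-triples cannot detect it: they do not distinguish $D_8$ from $Q_8$ above a faithful character of a cyclic subgroup of order $4$. Our main result deals with all four parts at once.

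\begin{thmA}
Let $G$ be a finite group such that every non-abelian simple section of $G$ satisfies the inductive Turull condition for $p$ (Definition \ref{inductive}). Then Turull's conjecture holds for $G$ and $p$. Moreover, $\Omega$ can be chosen $\Aut(G)_D$-equivariant, and such that $\chi$ and $\Omega(\chi)$ define the same element of the Brauer group of $\Q_p(\chi)$.
\end{thmA}

In fact we prove that $G$ itself has the property required of quasisimple groups in Definition \ref{inductive}, as D.~Rossi did for the McKay conjecture \cite{Ros}. Our condition asks more than those of \cite{NSV} and \cite{Ch1}, since it includes (c) and (d) for quasisimple groups. However, Theorem A is one case of Theorem \ref{reduction}, which is valid over every field $K\supseteq\Q_p$. For a suitable $K$, that theorem yields the Galois--McKay and Alperin--McKay--Navarro conjectures under the original hypotheses of \cite{NSV} and \cite{Ch1} (Proposition \ref{compare}).

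We verify the new condition for all simple groups with cyclic Sylow $p$-subgroups, and obtain an unconditional result.

\begin{thmB}
The conclusions of Theorem A hold for every finite group whose composition factors have cyclic (possibly trivial) Sylow $p$-subgroups.
\end{thmB}

This contains the $p$-solvable case and the case of a cyclic Sylow subgroup. As far as we know, it is new even for the Galois--McKay conjecture. Without Galois action, the inductive condition for cyclic blocks is due to Koshitani and Sp\"ath \cite{KS}. With Galois action, the case where $|S|_p=p$ and the simple group $S$ has trivial Schur multiplier and no outer automorphisms is in \cite{Ch1}. We do not prove Turull's conjecture, or the Galois--McKay conjecture, for all finite groups. For that, the inductive condition must still be verified for the simple groups with non-cyclic Sylow $p$-subgroups.

\medskip

We replace $\cH$-triples by bimodules on which group automorphisms and Galois automorphisms act together. The link between character triples and graded Morita equivalences is due to Marcus and Minu\c t\u a \cite{MM}. Blocks are controlled by a single congruence between traces, a relative of the criterion in \cite[Theorem 4.4]{NS}. These notions are set up in Section \ref{corr}, and Section \ref{new} shows how they behave with respect to normal subgroups. Section \ref{cond} contains the inductive condition. Theorem A is proved in Section \ref{red}, by an induction whose outline goes back to \cite{Mur} and \cite{NS}. The main step there is a Dade--Glauberman--Nagao correspondence over $\Q_p$. We derive it from Dade's classification of endo-permutation modules for abelian groups, so we also obtain another proof of the $p$-solvable case. Theorem B is proved in Section \ref{cyc}.

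\section{Correspondences}\label{corr}

Fix a field $K\supseteq\Q_p$ with algebraic closure $E$, and let $\cG=\Gal(E/K)$. For Theorems A and B one takes $K=\Q_p$. Let $\cO$ be the valuation ring of $\overline\Q_p\subseteq E$, with maximal ideal $\fm$ and residue field $k$. The sign $\equiv$ denotes congruence modulo $\fm$. Characters take values in $E$, and $W_\chi$ is a module affording $\chi$. For $\chi\in\Irr(G)$ we write
$$\cod(\chi)=|G|/\chi(1)=p^{d(\chi)}r(\chi).$$
The automorphism $h\mapsto ghg^{-1}$ is denoted by $c_g$.

We use the block theory of \cite{Nav98}, and identify blocks with their idempotents in $\cO G$. Recall the following facts on a $G$-invariant block $b$ of $L\nor G$ (\cite[9.6, 9.17, 9.26]{Nav98}).
\begin{enumerate}
\item[(B1)] If $D$ is a defect group of a block of $G$ covering $b$, then $D\cap L$ is a defect group of $b$.
\item[(B2)] If $G/L$ is a $p$-group, then $b$ is also a block of $G$, and its defect groups $D$ in $G$ satisfy $G=LD$.
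\end{enumerate}

Let $x\in\Aut(G)$ fix $\chi\in\Irr(G)$. An {\bf $x$-intertwiner} of $W_\chi$ is a linear bijection $f$ of finite order with $f(gw)=x(g)f(w)$ for $g\in G$ and $w\in W_\chi$. It exists and is unique up to a root of unity.

\begin{lem}\label{trace}
Let $f$ be an $x$-intertwiner of $W_\chi$, where $x$ centralizes the $p$-subgroup $R$ of $G$.
\begin{enumerate}
\item[(a)] If $u\in\cO G$ commutes with $R$, and $\Br_R(u)$ is the part of $u$ supported on $\bC_G(R)$, then $\tr(fu)\equiv\tr(f\Br_R(u))$.
\item[(b)] If $\tr f\not\equiv0$, then $|R|\le p^{d(\chi)}$ and $R$ lies in a defect group of $\bl(\chi)$.
\end{enumerate}
\end{lem}

\begin{proof}
The function $g\mapsto\tr(fg)$ takes values in $\cO$ and is constant on $R$-conjugacy classes. This gives (a). Taking $u=\bl(\chi)$, we get the last claim of (b). After scaling, $f$ extends $W_\chi$ to $G\rtimes\langle x\rangle$. The class sum of $x$ acts as $\cod(\chi)\tr(f)/|\bC_G(x)|$. This is an algebraic integer, so $|R|\le p^{d(\chi)}$.
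\end{proof}

\begin{lem}\label{height}
Let $D$ be a $p$-subgroup of $G$, and let $\chi\in\Irr(G)$.
\begin{enumerate}
\item[(a)] We have $\chi\in\Irr_0(G|D)$ if and only if $p^{d(\chi)}=|D|$ and $\chi(g)\not\equiv0$ for some $g\in\bC_G(D)$.
\item[(b)] Let $\chi\in\Irr_0(G|D)$ and $\psi\in\Irr_0(\bN_G(D)|D)$. Then $\bl(\psi)^G=\bl(\chi)$ if and only if $r(\chi)\chi(g)\equiv r(\psi)\psi(g)$ for all $g\in\bC_G(D)$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $p^{d(\chi)}=|D|$ and $g\in\bC_G(D)$. The value of the central character on the class sum of $g$ is
$$\omega_\chi(g^G)=r(\chi)\chi(g)/|\bC_G(g):D|.$$
So $\chi(g)\not\equiv0$ if and only if $D$ is a Sylow subgroup of $\bC_G(g)$ and $\omega_\chi(g^G)\not\equiv0$. By the min--max theorem, such a $g$ exists if $D$ is a defect group of $\bl(\chi)$. Conversely, if it exists, then $D$ contains a defect group, and defect groups have order at least $p^{d(\chi)}$. This proves (a).

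Put $H=\bN_G(D)$. If $D$ is not Sylow in $\bC_G(g)$, then it is not Sylow in $\bC_H(g)$, and both sides in (b) vanish. Otherwise Sylow's theorems give $g^G\cap\bC_G(D)=g^H$ and $|\bC_G(g):\bC_H(g)|\equiv1$. The congruence then says that the central characters of $\bl(\chi)$ and $\bl(\psi)^G$ agree on $g^G$. Blocks with defect group $D$ are separated by the classes with defect group $D$, and (b) follows.
\end{proof}

We need a canonical form of the passage to a central extension. Let $L\nor I$, let $\theta\in\Irr(L)$ be $I$-invariant, and let $W=W_\theta$. Define the finite group
$$\widetilde I=\{(g,f)\in I\times \mathrm{GL}(W)\mid f(lw)=(glg^{-1})f(w)\text{ for all }l\in L,\ w\in W,\ \ \det(f)^{|L|}=1\}.$$
The action of $L$ on $W$ embeds $L$ as a normal subgroup of $\widetilde I$. The quotient $\widehat I=\widetilde I/L$ is a central extension of $I/L$ by a group $Z_\theta$ of scalars. For $L\le J\le I$ let $\widehat J$ be the preimage of $J/L$. The simple $EJ$-modules over $\theta$ are the modules $W\otimes W_\zeta$, where $\zeta\in\Irr(\widehat J)$ lies over the character $z\mapsto z^{-1}$ of $Z_\theta$. We denote their characters by $\theta\otimes\zeta$. Thus
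\begin{equation}\label{codegree}
\cod(\theta\otimes\zeta)=\cod(\theta)\cod(\zeta)/|Z_\theta|.
\end{equation}
For a $p$-subgroup $D$ of $I$, let $D^*$ be the unique Sylow $p$-subgroup of $\widehat{LD}$.

Suppose that $x\in\Aut(I)$ stabilizes $L$ and $\theta$, and let $t$ be an $x$-intertwiner of $W$. Then $(g,f)\mapsto(x(g),tft^{-1})$ induces an automorphism $\hat x$ of $\widehat I$, and
\begin{equation}\label{centralizes}
\text{if $x$ centralizes $D$ and $\tr t\ne0$, then $\hat x$ centralizes $D^*$.}
\end{equation}
Indeed, if $(g,f)\in\widetilde I$ with $g\in D$, then $f^{-1}tf=zt$ for a scalar $z$, and taking traces gives $z=1$.

The next lemma is essentially known (compare \cite[Proposition 2.5]{NS}).

\begin{lem}\label{clifford}
\begin{enumerate}
\item[(a)] Let $L\nor G$ and $\chi\in\Irr(G)$. Consider the $D$-invariant constituents $\theta$ of $\chi_L$ whose Clifford correspondent lies in $\Irr_0(G_\theta|D)$. They form at most one $\bN_G(D)$-orbit, and they exist if $\chi\in\Irr_0(G|D)$.
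\item[(b)] In the notation above, suppose that $\eta=\theta\otimes\zeta\in\Irr_0(I|D)$. Then $\theta\in\Irr_0(L|D\cap L)$ and $\zeta\in\Irr_0(\widehat I|D^*)$, and $D$ is a defect group of $\bl(\theta)$ as a block of $LD$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The first claim follows from the conjugacy of defect groups in $G_\theta$. For the second, choose $g\in\bC_G(D)$ with $\chi(g)\not\equiv0$. Now $\chi(g)$ is the sum of the traces of $g$ on the $g$-stable $L$-homogeneous components of $W_\chi$. The group $D$ permutes these components and preserves the traces, so some $D$-stable component has trace $\not\equiv0$. Induction preserves codegrees, and Lemma \ref{height}(a) applies.

(b) Choose $g\in\bC_I(D)$ with $\eta(g)\not\equiv0$, and let $(g,t)\in\widetilde I$ have image $\hat g\in\widehat I$. As $\eta(g)=\tr(t)\zeta(\hat g)$, both factors are units. By \eqref{centralizes}, $\hat g$ centralizes $D^*$. Lemma \ref{trace}(b) gives $p^{d(\theta)}\ge|D\cap L|$ and $p^{d(\zeta)}\ge|D^*|$, and \eqref{codegree} forces equality in both. The first two claims now follow from (B1) and Lemma \ref{height}(a). The defect groups of $b=\bl(\theta)$ in $LD$ have order $|D|$, by (B1) and (B2). Finally $0\not\equiv\eta(gb)\equiv\eta(g\Br_D(b))$, so one of them contains $D$.
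\end{proof}

We come to the main definition. Let $D$ be a $p$-subgroup of $G$. Let $\Gamma\le\Aut(G)_D$ contain $c_n$ for all $n\in\bN_G(D)$, and let $H$ be a $\Gamma$-stable subgroup of $G$ containing $\bN_G(D)$. The group $A=\Gamma\times\cG$ acts on the rings $EG$ and $EH$, and hence on characters and blocks.

\begin{defi}\label{def}
A {\bf $\Gamma$-correspondence} between $G$ and $H$ (at $D$) is an $(EG,EH)$-bimodule
$$V\cong\bigoplus_{\chi\in\mathcal X}\Hom_E(W_{\Omega(\chi)},W_\chi),$$
where $\mathcal X\subseteq\Irr(G)$ and $\Omega\colon\mathcal X\rightarrow\Irr(H)$ is injective, together with an additive action of $A$ on $V$ with open stabilizers. We require that
$$a(uvu')=a(u)a(v)a(u')\quad\text{and}\quad c_n(v)=nvn^{-1}$$
for $a\in A$, $u\in EG$, $u'\in EH$, $v\in V$ and $n\in\bN_G(D)$. We also require the following for all $\chi\in\mathcal X$ and $\psi=\Omega(\chi)$.
\begin{enumerate}
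\item[(C1)] $d(\chi)=d(\psi)$.
\item[(C2)] $r(\chi)\equiv\pm r(\psi)$.
\item[(C3)] Let $x\in\bC_\Gamma(D)$ fix $\psi$, let $f'$ be an $x$-intertwiner of $W_\psi$, and let $f$ be the $x$-intertwiner $x\otimes f'$ of $V\otimes_{EH}W_\psi\cong W_\chi$. Then
$$r(\chi)\tr f\equiv r(\psi)\tr f'.$$
\end{enumerate}
The correspondence is {\bf complete} if $\Omega$ is a bijection $\Irr_0(G|D)\rightarrow\Irr_0(H|D)$. We write $\bS(G,D)$ for the statement that there is a complete $\Aut(G)_D$-correspondence between $G$ and $\bN_G(D)$.
\end{defi}

The statement $\bS(G,D)$ holds if $D\nor G$: take the {\bf identity correspondence}, which is the ideal of $EG$ belonging to $\Irr_0(G|D)$. It also holds if $\Irr_0(G|D)$ is empty, with $V=0$, by Brauer's first main theorem.

\begin{lem}\label{basic}
Let $V$ be a $\Gamma$-correspondence between $G$ and $H$.
\begin{enumerate}
\item[(a)] The map $\Omega$ is $A$-equivariant and preserves central characters on $\bZ(G)$. Also $\chi\in\Irr_0(G|D)$ if and only if $\Omega(\chi)\in\Irr_0(H|D)$. Hence, if all members of $\Irr_0(G|D)$ and $\Irr_0(H|D)$ occur in $V$, then a summand of $V$ is a complete correspondence.
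\item[(b)] If $V$ is complete and $\bS(H,D)$ holds, then there is a complete $\Gamma$-correspondence between $G$ and $\bN_G(D)$.
\item[(c)] We have $K(\chi)=K(\Omega(\chi))$, and the two characters define the same element of the Brauer group of this field. If $V$ is complete and $H=\bN_G(D)$, then $\bl(\Omega(\chi))^G=\bl(\chi)$.
\end{enumerate}
\end{lem}

\begin{proof}
The group $A$ permutes the simple summands of $V$, and $c_z=1$ for $z\in\bZ(G)$. For $g\in\bC_G(D)$, take $x=c_g$ and $f'=g$ in (C3). Then $f=g$, so $r(\chi)\chi(g)\equiv r(\psi)\psi(g)$. Now Lemma \ref{height} gives (a) and the claim on blocks.

For (b), let $V'$ afford $\bS(H,D)$, with $\Gamma$ acting through $\Aut(H)_D$. Then $V\otimes_{EH}V'$, with the diagonal action, is as required.

By Galois descent, $V=E\otimes_KV^{\cG}$. So $V^{\cG}$ induces a Morita equivalence between the sums of the simple components of $KG$ and of $KH$ that belong to $\mathcal X$ and to $\Omega(\mathcal X)$. The isomorphism of centres is the one given by $\Omega$. This proves (c).
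\end{proof}

Galois descent also shows that a correspondence over $\Q_p$ yields one over every $K$. We shall often use the following remark. Suppose that $A$ permutes a finite index set, and that for one index $i$ in each orbit we have a bimodule $V_i$ with an action of $A_i$. Inducing from $A_i$ to $A$ defines $V_j$ for all $j$, together with an action of $A$ on $\bigoplus_jV_j$. Conditions (C1)--(C3) pass from $V_i$ to its conjugates. We call this {\bf transport}.

\begin{rem}\label{variants}
There are weaker variants of Definition \ref{def}. One may omit (C2). One may also omit (C3), provided that only Sylow $p$-subgroups $D$ are considered; we call this the {\bf block-free} variant. The results of Sections \ref{corr}--\ref{red} hold in each variant, apart from the claim on blocks in Lemma \ref{basic}(c). Indeed, (C2) is only used to prove (C2). Condition (C3) is only used to prove (C3), and to show that $\Omega$ respects the sets $\Irr_0$ as in Lemma \ref{basic}(a). For Sylow subgroups the latter follows from (C1). Finally, if $D$ is a Sylow subgroup, then so are all the $p$-subgroups for which we assume $\bS$.
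\end{rem}

\section{New correspondences from given ones}\label{new}

We keep the notation $G$, $D$, $\Gamma$ and $A$. In this section $L$ is a $\Gamma$-stable normal subgroup of $G$. The first result lifts a correspondence from $L$ to $G$.

\begin{thm}\label{up}
Let $Q=D\cap L$, $H=\bN_G(Q)$ and $M=\bN_L(Q)$, and assume that $G=LH$. Let $V$ be a complete $\Gamma_L$-correspondence between $L$ and $M$ at $Q$, where $\Gamma_L$ contains the automorphisms of $L$ induced by $\Gamma$ and by $H$. Then there is a complete $\Gamma$-correspondence between $G$ and $H$ at $D$.
\end{thm}

\begin{proof}
Let $\widehat V=V\otimes_{EM}EH$, with $A$ acting diagonally, and put
$$(lh)(v\otimes y)=l\,c_h(v)\otimes hy\qquad(l\in L,\ h\in H).$$
Since $c_m(v)=mvm^{-1}$ for $m\in M$, this defines a left action of $G$. The two identities in Definition \ref{def} are immediate.

The functor $\widehat V\otimes_{EH}-=V\otimes_{EM}-$ is an equivalence from the $EH$-modules lying over $\Irr_0(M|Q)$ to the $EG$-modules lying over $\Irr_0(L|Q)$. Its inverse is $\Hom_{EL}(V,-)$, where $h\in H$ acts by $\alpha\mapsto h\alpha c_h^{-1}$: the unit and counit commute with $H$, and they are bijective because $V$ is a Morita bimodule. So $\widehat V$ has the shape required in Definition \ref{def}.

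Let $\psi\in\Irr(H)$ correspond to $\chi\in\Irr(G)$. Write $W_\psi=\bigoplus_\varphi W_\varphi\otimes U_\varphi$, where $\varphi$ runs over the constituents of $\psi_M$. Then $W_\chi=\bigoplus_\varphi W_\theta\otimes U_\varphi$, where $\theta$ corresponds to $\varphi$ under $V$. As $|G:L|=|H:M|$, we get
$$\cod(\chi)/\cod(\psi)=\cod(\theta)/\cod(\varphi),$$
which gives (C1) and (C2).

Let $x$, $f'$ and $f$ be as in (C3). Only the $x$-fixed $\varphi$ contribute to the traces. On such a summand $f'=f'_\varphi\otimes u_\varphi$, with both factors of finite order, and $f=(x\otimes f'_\varphi)\otimes u_\varphi$. Since $x$ centralizes $Q$, we may apply (C3) for $V$ to each term. This proves (C3) for $\widehat V$.

By Lemma \ref{clifford}, the members of $\Irr_0(G|D)$ lie over $\Irr_0(L|Q)$, and those of $\Irr_0(H|D)$ lie over $\Irr_0(M|Q)$. Now apply Lemma \ref{basic}(a).
\end{proof}

The second result lifts correspondences from central extensions of subgroups of $G/L$. It takes the place of Ladisch's theorem in \cite{NSV}. A similar semilinear action on a central extension is used in \cite{Ch1}.

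\begin{thm}\label{central}
Assume that $\bS(\widehat{G_\theta},D^*)$ holds for every $D$-invariant $\theta\in\Irr(L)$. Then there is a complete $\Gamma$-correspondence between $G$ and $T=L\bN_G(D)$.
\end{thm}

\begin{proof}
Let $\Theta$ be the set of $D$-invariant $\theta\in\Irr(L)$ that lie under a member of $\Irr_0(G_\theta|D)$ or of $\Irr_0(T_\theta|D)$. This set is $A$-stable.

\step{Step 1. The inertia groups.}
Let $\theta\in\Theta$, $I=G_\theta$ and $W=W_\theta$. By Lemma \ref{clifford}(b) and the Frattini argument, $\bN_I(LD)=L\bN_I(D)=T_\theta$. Hence $\widehat{T_\theta}=\bN_{\widehat I}(D^*)$.

For $a=(\gamma,\sigma)\in A_\theta$ there is a $\sigma$-semilinear bijection $t_a$ of $W$ with $t_a(lw)=\gamma(l)t_a(w)$, unique up to a scalar. The rule $(g,f)\mapsto(\gamma(g),t_aft_a^{-1})$ defines an action of $A_\theta$ on $\widetilde I$. Its kernel is open, since the finitely many matrices involved have entries in a finite extension of $K$. We obtain a continuous homomorphism
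$$A_\theta\rightarrow\Aut(\widehat I)_{D^*}\times\cG,\qquad a\mapsto(\hat a,\sigma).$$
As $\hat a$ acts on $Z_\theta$ as $\sigma$ does, the image fixes the character $z\mapsto z^{-1}$ of $Z_\theta$. Let $V^*$ be the part lying over this character in a correspondence affording $\bS(\widehat I,D^*)$. Put
$$V_\theta=\End_E(W)\otimes V^*.$$
The group $\widetilde I$ acts diagonally on the left, and the preimage of $T_\theta$ acts diagonally on the right. The scalars $Z_\theta$ act trivially, so $V_\theta$ is an $(EI,ET_\theta)$-bimodule. Let $a\in A_\theta$ act as conjugation by $t_a$ on the first factor and as $(\hat a,\sigma)$ on the second. If $n\in\bN_I(D)$ and $(n,f)\in\widetilde I$, then we can take $t_{c_n}=f$, and so $c_n$ acts as conjugation by $n$.

The bimodule $V_\theta$ pairs $\theta\otimes\zeta$ with $\theta\otimes\zeta'$ whenever $V^*$ pairs $\zeta$ with $\zeta'$. By \eqref{codegree}, it satisfies (C1) and (C2). In (C3), with $x\in\bC_\Gamma(D)$ fixing $\theta$, the two intertwiners have the form $t\otimes f_1'$ and $t\otimes(\hat x\otimes f_1')$, where $t$ is an $x$-intertwiner of $W$. If $\tr t=0$, both traces vanish. Otherwise $\hat x$ centralizes $D^*$ by \eqref{centralizes}, and (C3) for $V^*$ applies.

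By Lemma \ref{clifford}(b), all members of $\Irr_0(I|D)$ and of $\Irr_0(T_\theta|D)$ over $\theta$ occur in $V_\theta$. Arguing as in Lemma \ref{basic}(a), we replace $V_\theta$ by the summand that pairs exactly these characters. By transport, we may assume that $A$ acts on $\bigoplus_{\theta\in\Theta}V_\theta$.

\step{Step 2. Induction to $G$ and $T$.}
The group $A$ acts diagonally on
$$\bigoplus_{\theta\in\Theta}EG\otimes_{EG_\theta}V_\theta\otimes_{ET_\theta}ET.$$
Each $n\in\bN_G(D)$ also defines a bimodule automorphism $u\otimes v\otimes u'\mapsto un^{-1}\otimes c_n(v)\otimes nu'$. This is the identity on the summand of $\theta$ if $n$ fixes $\theta$. Let $V$ be the space of coinvariants for this action of $\bN_G(D)$. Then $A$ acts on $V$, the element $c_n$ acts as conjugation by $n$, and $V$ has one summand for each $\bN_G(D)$-orbit on $\Theta$.

So $V$ pairs $\chi=\eta^G$ with $\psi=(\eta')^T$ whenever some $V_\theta$ pairs $\eta$ with $\eta'$. By Lemma \ref{clifford}(a), applied in $G$ and in $T$, no character occurs twice, and all members of $\Irr_0(G|D)$ and $\Irr_0(T|D)$ occur. Conditions (C1) and (C2) hold because induction preserves codegrees.

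Let $x$, $f'$ and $f$ be as in (C3). Write $\tr f$ as a sum over the $x$-stable $L$-homogeneous components of $W_\chi$. Since $f$ commutes with $D$, only the $D$-stable components contribute modulo $\fm$. By Lemma \ref{trace}(b), such a component contributes only if $D$ lies in a defect group of the Clifford correspondent that it affords. These correspondents are conjugate to $\eta$, so $D$ is then a defect group. By Lemma \ref{clifford}(a), we are left with the $x$-fixed characters $\theta_1$ in the $\bN_G(D)$-orbit of $\theta$. The same is true for $\tr f'$. For each such $\theta_1$, the component of $W_\chi$ is the tensor product of $V_{\theta_1}$ with the component of $W_\psi$, and $f$ acts on it as $x\otimes f'$. Thus (C3) follows term by term from Step 1, and Lemma \ref{basic}(a) completes the proof.
\end{proof}

\section{The inductive Turull condition}\label{cond}

\begin{defi}\label{inductive}
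A non-abelian simple group $S$ satisfies the {\bf inductive condition over $K$} if the following holds for every quasisimple group $X$ with $X/\bZ(X)\cong S$ and every non-central $p$-subgroup $R$ of $X$. There is an $\Aut(X)_R$-stable subgroup $M$ with $\bN_X(R)\le M<X$, and there is a complete $\Aut(X)_R$-correspondence between $X$ and $M$ at $R$. For $K=\Q_p$ we call this the {\bf inductive Turull condition} for $p$.
\end{defi}

The condition is empty if $p$ does not divide $|S|$. In the reduction it is used through the following result.

\begin{thm}\label{products}
Let $S$ be a non-abelian simple group. Assume $\bS(X,R)$ for all quasisimple $X$ with $X/\bZ(X)\cong S$ and all $p$-subgroups $R$ of $X$. If $L/\bZ(L)\cong S^n$, then $\bS(L,Q)$ holds for every $p$-subgroup $Q$ of $L$.
\end{thm}

\begin{proof}
We may assume that $\Irr_0(L|Q)$ is not empty. Let $U$ be the universal covering group of $S$, and let $Z=\bZ(L)$. There is an epimorphism $\pi\colon U^n\times Z\rightarrow L$ with central kernel $Y$, and the action of $\Aut(L)$ lifts to a homomorphism
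$$\Aut(L)\rightarrow(\Aut(U)\wr\mathsf S_n)\times\Aut(Z).$$
Let $\widetilde Q$ be the Sylow $p$-subgroup of $\pi^{-1}(Q)$. Its normalizer is $\pi^{-1}(\bN_L(Q))$. By \cite[9.9, 9.10]{Nav98}, inflation identifies $\Irr_0(L|Q)$ with the members of $\Irr_0(U^n\times Z|\widetilde Q)$ that are trivial on $Y$, and likewise for the normalizers. Being a defect group, $\widetilde Q$ has the form $R_1\times\dots\times R_n\times Z_p$, with $\bZ(U)_p\le R_i\le U$.

For each $p$-subgroup $R$ with $\bZ(U)_p\le R\le U$ we define a bimodule $V_R$. If $R$ is central, it is the identity correspondence. Otherwise $V_R=\bigoplus_{Z_0\le\bZ(U)}V_{R,Z_0}$, where $V_{R,Z_0}$ is the part of a correspondence affording $\bS(U/Z_0,RZ_0/Z_0)$ on which the central characters are faithful. We choose these for representatives of the $\Aut(U)$-orbits of pairs $(R,Z_0)$ and use transport. Then $\Aut(U)\times\cG$ acts on $\bigoplus_RV_R$.

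Let $V$ be the part of $V_{R_1}\otimes\dots\otimes V_{R_n}\otimes EZ$ on which $Y$ acts trivially. The group $\Aut(L)_Q\times\cG$ acts on $V$, with $\mathsf S_n$ permuting the factors. This is a bimodule of the required shape, and (C1) and (C2) hold because codegrees are multiplicative.

Let $x$ be as in (C3), and let $\chi_1\times\dots\times\chi_n\times\mu$ be the inflation of $\chi$. The lift $\tilde x$ of $x$ satisfies $[\widetilde Q,\tilde x]\le Y$. If $R_i$ is not central, it follows that $\tilde x$ stabilizes the $i$th factor $U_i$, and that
$$[R_i,\tilde x]\le Y\cap U_i\le \bZ(U_i)\cap\ker\chi_i.$$
So (C3) for the corresponding quotient of $U$ applies to this factor. The product of $Z$ and the remaining factors is $\tilde x$-stable and carries the identity correspondence, so there the two traces are equal. Multiplying these relations gives (C3).
\end{proof}

We now compare our condition with the earlier ones. Every field has a regular extension that is pseudo algebraically closed, and all finite extensions of such a field have trivial Brauer group (see \cite[Chapters 11 and 13]{FJ}). Let $K_\infty$ be such an extension of $\Q_p$. Every $\Q_p$-valued character is afforded over $K_\infty$, and the absolute Galois group of $K_\infty$ maps onto that of $\Q_p$. The latter acts on characters as the group $\cH$ of \cite{NSV} does. So a correspondence over $K_\infty$ gives an $\cH$-equivariant bijection.

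\begin{pro}\label{compare}
Let $S$ be a non-abelian simple group, and omit {\rm(C2)}.
\begin{enumerate}
\item[(a)] The inductive Galois--McKay condition of \cite{NSV} for $S$ implies the block-free inductive condition over $K_\infty$.
\item[(b)] The condition {\rm iAMN} of \cite{Ch1} for $S$ implies the inductive condition over $K_\infty$.
\end{enumerate}
\end{pro}

\begin{proof}
Let $U$ be the universal covering group of $S$. For each relevant $R$, with $\Gamma=\Aut(U)_R$, both conditions provide a subgroup $M$ and a $\Gamma\times\cH$-equivariant bijection $\theta\mapsto\varphi$. They also provide projective representations $\cP$ of $U\rtimes\Gamma_\theta$ and $\cP'$ of $M\rtimes\Gamma_\theta$, associated with $\theta$ and $\varphi$. (In (b) we inflate these from the quotients by $Z_0=\bZ(U)\cap\ker\theta$.) The factor sets agree, so
$$v\mapsto\cP(g\gamma)\,v\,\cP'(m\gamma)^{-1}$$
is a representation of $(U\times M)\rtimes\Gamma_\theta$ on $\Hom(W_\varphi,W_\theta)$. Let $\xi$ be its character. The scalars of $\cP$ and $\cP'$ agree on the elements $n^{-1}c_n$, so $c_n$ acts as conjugation by $n$ for $n\in\bN_U(R)$. Each element of $(\Gamma\times\cH)_\theta$ transforms $\cP$ and $\cP'$ into multiples of themselves by the same function, up to similarity. Hence it fixes $\xi$.

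Induce $\xi$ to $(U\times M)\rtimes\Gamma$, add the distinct $\cH$-conjugates, and sum over the $\Gamma\times\cH$-orbits of characters $\theta$. The result is $\Q_p$-valued, and its restriction to $U\times M$ is $\sum_\theta\theta\times\overline\varphi$. A $K_\infty$-module affording it gives the required bimodule for $U$, and its summands give those for the central quotients of $U$. This proves (a).

In (b) it remains to check (C3), and it suffices to do so in $X=U/Z_0$. Let $D$ be the image of $R$, and write $M$ also for the image of $M$. Let $x\in\Gamma_\theta$ centralize $D$. After a common scaling, $\cP(x)$ and $\cP'(x)$ define extensions $\tilde\theta$ to $X\rtimes\langle x\rangle$ and $\tilde\varphi$ to $M\rtimes\langle x\rangle$, and iAMN requires that $\bl(\tilde\varphi)$ induce to $\bl(\tilde\theta)$. By Lemma \ref{trace}(b) we may assume that $D$ is Sylow in $\bC_X(x)$. We have
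$$\omega_{\tilde\theta}(x^X)\equiv\sum\omega_{\tilde\varphi}(y^M),$$
summed over the $M$-classes in $x^X\cap Mx$. A power of the class sum of $y$ lies in $\bZ(\cO M)$ and is a relative trace from a Sylow $p$-subgroup of $\bC_M(y)$. So the term of $y$ vanishes unless $\bC_M(y)$ contains an $M$-conjugate of $D$, and then $y\in x^M$ by Sylow's theorem. Thus $\omega_{\tilde\theta}(x^X)\equiv\omega_{\tilde\varphi}(x^M)$. Since $|\bC_X(x):\bC_M(x)|\equiv1$, this is (C3).
\end{proof}

\section{The reduction}\label{red}

We first treat the Dade--Glauberman--Nagao situation. The use of endo-permutation modules here goes back to Dade. For the coprime case with fields of values and Schur indices see \cite{T08b} and \cite{Lad}, and for central defect groups without Schur indices see \cite{NS} and \cite{Ch3}.

Let $P$ be a $p$-group. For a $kP$-module $B$, let $B(P)$ be its Brauer quotient. If $B$ is a permutation module, then an endomorphism commuting with $P$ has the same trace on $B$ as on $B(P)$, because its diagonal entries are constant on $P$-orbits. Consider the $kP$-modules $B$ such that $\End_k(B)$ is a permutation module with non-zero Brauer quotient. Two of them are equivalent if they have a common indecomposable summand with vertex $P$, and then $\Hom_k$ between them is a permutation module. The equivalence classes form a group under $\otimes$. We use the following theorem of Dade \cite{Da}.

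\smallskip
{\em If $P$ is abelian, this group is the direct sum, over the proper subgroups $R$ of $P$, of the cyclic groups generated by the augmentation ideals $I_R$ of $k[P/R]$. The class of $I_R$ has order $1$ if $|P/R|=2$, order $2$ if $P/R$ is cyclic of larger order, and infinite order otherwise.}

\begin{thm}\label{dgn}
Let $G=LD$, where $L\nor G$ and $D$ is a $p$-subgroup. Assume that $Q=D\cap L$ is central in $G$ and that $P=D/Q$ is abelian. Let $\Gamma$ be the stabilizer of $L$ and $D$ in $\Aut(G)$. Then there is a complete $\Gamma$-correspondence between $G$ and $H=\bN_G(D)$.
\end{thm}

\begin{proof}
We may assume that $K=\Q_p$. Let $C=\bC_L(D)$ and $Y=CD$. Since $[\bN_L(D),D]\le Q$, the group $H/C$ is a $p$-group.

\step{Step 1. The blocks.}
By Lemma \ref{clifford} and (B2), a block $b$ of $G$ with defect group $D$ is also a block of $L$, with central defect group $Q$. So for each $\nu\in\Irr(Q)$ there is exactly one character $\theta_\nu\in\Irr(L)$ in $b$ over $\nu$. All the $\theta_\nu$ reduce to the same simple module $F$, and $\End_k(F)=k[L/Q]\bar b$, where the bar denotes the image. The height zero characters of $G$ in $b$ are the extensions of the $\theta_\nu$. Reducing one of them makes $F$ a $k[G/Q]$-module.

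The Brauer correspondent $b^*$ of $b$ is congruent to $\Br_D(b)\in\cO C$, so it is the sum of an $H$-orbit of blocks of $C$. Let $b_0$ be one of these. By the Fong--Reynolds theorem, (B1) and (B2), the stabilizer of $b_0$ in $H$ is $Y$, and $b_0$ has defect group $Q$ in $C$. Let $\theta'_\nu\in\Irr(C)$ be its character over $\nu$, and $F_0$ its simple module. The height zero characters of $b^*$ are the distinct characters $(\theta'_\nu\cdot\lambda)^H$, where $\lambda$ runs over the linear characters of $D$ and $\nu=\lambda_Q$.

\step{Step 2. The $kP$-module $\bar U=\Hom_{kC}(F_0,F)$ is endo-permutation, and $\End_k(\bar U)(P)=k$.}
Let $j$ be a primitive idempotent of the matrix algebra $k[C/Q]\bar b_0$. Then $\bar U\cong jF$, so $\End_k(\bar U)=j\,k[L/Q]\bar b\,j$ is a summand of a permutation $kP$-module. We have $\bC_{L/Q}(P)=\bN_L(D)/Q$. Since $b$ is supported on $p$-regular elements and $Q$ is central, the Brauer homomorphism of $k[L/Q]$ maps $\bar b$ to $\bar b^*$. Also $b_0gb_0=0$ for $g\in\bN_L(D)\setminus C$. Hence
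$$\End_k(\bar U)(P)=j\,k[\bN_L(D)/Q]\,j=j\,k[C/Q]\,j=k.$$
In particular $u=\dim\bar U$ satisfies $u^2\equiv1$, that is, $u\equiv\pm1$. Note that $u$ is the multiplicity of $\theta'_\nu$ in $(\theta_\nu)_C$, for every $\nu$.

\step{Step 3. The bijection.}
Let $\chi$ extend $\theta_\nu$. The group $D$ acts on the $u$-dimensional space $\Hom_{EC}(W_{\theta'_\nu},W_\chi)$, with $Q$ acting by $\nu$. Let $\lambda$ be the unique linear character of $D$ such that $\lambda^u$ is the determinant of this action. Then $\lambda_Q=\nu$, and we define
$$\Omega(\chi)=(\theta'_\nu\cdot\lambda)^H.$$
Multiplying $\chi$ by a character of $G/L\cong P$ multiplies $\lambda$ by the same character.

Conversely, suppose that $\nu$ extends to a linear character $\lambda$ of $D$. Let $\cP$ be a projective representation of $G$ associated with $\theta_\nu$, with factor set $\alpha$ inflated from $P$. The operators $\lambda(g)^{-1}\cP(g)$, for $g\in D$, give a projective representation of $P$ with factor set $\alpha$ on a space of dimension $u$. As $p\nmid u$, the class of $\alpha$ is trivial, and $\theta_\nu$ extends to $G$.

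Therefore $\Omega$ is a bijection between the height zero characters of $b$ and of $b^*$. It does not depend on $b_0$, since the possible choices are $H$-conjugate. Letting $b$ vary, we obtain a bijection $\Irr_0(G|D)\rightarrow\Irr_0(H|D)$ that satisfies (C1). The construction is canonical, so $\Omega$ is $A$-equivariant. By transport, it suffices to construct the action of $A_\chi$ on one summand $\Hom_E(W_\psi,W_\chi)$, where $\psi=\Omega(\chi)$.

\step{Step 4. A projective action.}
Let $\rho=\theta'_\nu\cdot\lambda\in\Irr(Y)$, and let $A_0$ be the stabilizer of $b_0$ in $A_\chi$. It fixes $\rho$. Choose a $G$-stable $\cO$-lattice $\Lambda\subseteq W_\chi$ and a $Y$-stable $\cO$-lattice $\Lambda_0\subseteq W_\rho$. They are unique up to scalars, because their reductions are simple. So for $a\in A_0$ there are semilinear bijections $t$ of $\Lambda$ and $t'$ of $\Lambda_0$ that are compatible with the action of $a$ on $\cO G$ and $\cO Y$. They define a map $s\colon v\mapsto tvt'^{-1}$ on $V_0=\Hom_E(W_\rho,W_\chi)$, which is determined by $a$ up to a factor in $\cO^\times$. The pairs $(a,s)$ form a group $\mathcal E$, an extension of $A_0$ by $\cO^\times$. For $y\in Y$ it contains the pair $e_y=(c_y,\ v\mapsto yvy^{-1})$.

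The group $\mathcal E$ acts on $U=\Hom_{\cO C}(\Lambda_0,\Lambda)$. Since $\cO C$ acts on $\Lambda_0$ as a full matrix algebra, $b_0\Lambda=U\otimes\Lambda_0$ and $U/\fm U=\bar U$. The elements $e_y$ act trivially on $U$ for $y\in C$. For $y\in D$ they induce the $kP$-module structure of $\bar U$, and they have determinant $1$ on $U$ by the choice of $\lambda$.

\step{Step 5. The extension $\mathcal E$ splits.}
By Dade's theorem, $\bar U$ is equivalent to
$$J=\bigotimes_{R<P}I_R^{\otimes n_R},$$
where negative exponents denote powers of the dual. The $n_R$ are unique if we take them to be $0$ or $1$ for classes of order $2$, and $0$ for trivial classes. The class of $\bar U$ is $A_0$-invariant by Step 4, and the $I_R$ are defined over $\mathbb F_p$. Hence $n_{a(R)}=n_R$ for $a\in A_0$. So $A_0$ acts semilinearly on $J$, permuting the factors, compatibly with its action on $P$. The elements of $\Gamma\cap A_0$ that centralize $P$ act trivially on $J$.

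Since $\End_k(I_R)$ is the sum of $k$ and a free $k[P/R]$-module, we have $\End_k(J)(P)=k$. Thus $J$ and $\bar U$ each have exactly one indecomposable summand with vertex $P$, and
$$\ell=\Hom_k(J,\bar U)(P)$$
has dimension $1$. In particular $u\dim J\equiv1$. The group $\mathcal E$ acts semilinearly on $\ell$, with $\cO^\times$ acting through $k^\times$. The $e_y$ act trivially on $\ell$, because they act linearly through a $p$-group.

Fix generators $\ell_0$ of $\ell$ and $\delta$ of $\bigwedge^uU$. Write $\cO^\times=\mu\times(1+\fm)$, where $\mu\cong k^\times$ is the group of roots of unity of $p'$-order. Let $\mathcal E_0$ be the subgroup of those elements of $\mathcal E$ that fix $\ell_0$ and map $\delta$ into $\mu\delta$. Each $a\in A_0$ has exactly one preimage $(a,s)$ in $\mathcal E_0$. Indeed, the first requirement determines the $\mu$-part of the scalar factor in $s$. The second determines the other part, because raising to the power $u$ is bijective on $1+\fm$.

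So $\mathcal E_0\cong A_0$, and $\mathcal E_0$ contains all the $e_y$. We obtain an action of $A_0$ on $V_0$ in which $c_y$ is conjugation by $y$. It has open stabilizers: in bases of $\Lambda$ and $\Lambda_0$, a small open subgroup of $\cG$ acts on the coordinates and fixes $\ell_0$ and $\delta$.

Now $A_0$ acts diagonally on $V_0\otimes_{EY}EH\cong\Hom_E(W_\psi,W_\chi)$, and we let $c_h$ act as conjugation by $h$ for $h\in H$. We have $A_\chi=\{c_h\mid h\in H\}A_0$, and $c_h\in A_0$ only if $h\in Y$. So the two actions combine to an action of $A_\chi$.

\step{Final step. The congruences.}
Let $x\in\bC_\Gamma(D)$ lie in $A_0$. It commutes with $P$ on $\Hom_k(J,\bar U)$, and acts trivially on $J$ and on $\ell$. Hence $\dim J\cdot\tr(x|\bar U)=1$, that is, $\tr(x|U)\equiv u$.

Now let $x$, $f'$ and $f$ be as in (C3). By Lemma \ref{trace}(a), $\tr f\equiv\tr(fb^*)$. So $\tr f$ and $\tr f'$ are congruent to sums over the $x$-fixed $H$-conjugates of $b_0$. If $x$ fixes $b_0$, then $f$ acts as $x\otimes f'$ on $b_0W_\chi=U\otimes_\cO b_0W_\psi$, and so $\tr(fb_0)\equiv u\tr(f'b_0)$. The other terms are reduced to this one by conjugating with $H$. Therefore
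$$\tr f\equiv u\tr f'.$$
In particular $\chi(g)\equiv u\psi(g)$ for $g\in\bC_G(D)$. Since $\psi$ lies in $b^*$, Lemma \ref{height} gives $u\,r(\chi)\equiv r(\psi)$. This proves (C3), and also (C2), because $u\equiv\pm1$.
\end{proof}

We can now prove the general form of our main result.

\begin{thm}\label{reduction}
Let $K\supseteq\Q_p$ be a field. If every non-abelian simple section of the finite group $G$ satisfies the inductive condition over $K$, then $\bS(G,D)$ holds for every $p$-subgroup $D$ of $G$. The same is true in each variant of Remark \ref{variants}.
\end{thm}

\begin{proof}
We use induction on $|G:Z|$, where $Z=\bZ(G)$. Let $\Gamma=\Aut(G)_D$. We may assume that $D$ is not normal and that $\Irr_0(G|D)$ is not empty. In particular $\bO_p(G)\le D$.

\step{Step 1. It suffices to find a complete $\Gamma$-correspondence between $G$ and a proper subgroup $H\supseteq\bN_G(D)$.}
Since $Z\le H<G$, induction gives $\bS(H,D)$, and Lemma \ref{basic}(b) applies.

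\step{Step 2. We may assume that $G=L\bN_G(D)$ for every characteristic subgroup $L>Z$, and that $\bO_p(G)\le Z$.}
For $\theta\in\Irr(L)$, the group $\widehat{G_\theta}$ is a central extension of a subgroup of $G/L$, so the inductive hypothesis applies to it. By Theorem \ref{central} and Step 1, we are done unless $L\bN_G(D)=G$. If $\bO_p(G)\not\le Z$, then taking $L=\bO_p(G)Z$ shows that $D\nor G$, which we excluded.

\medskip
Now choose $L$ minimal among the characteristic subgroups that properly contain $Z$, and let $Q=D\cap L$. The group $L/Z$ is characteristically simple. It is not a $p$-group, by Step 2.

\step{Step 3. We may assume that $Q\le Z$.}
Otherwise $p$ divides $|L/Z|$, so $L/Z\cong S^n$ for a non-abelian simple group $S$, and $Z=\bZ(L)$. Let $X$ be quasisimple with $X/\bZ(X)\cong S$, let $R$ be a non-central $p$-subgroup of $X$, and let $M$ be as in Definition \ref{inductive}. Then $|M:\bZ(M)|<|S|\le|G:Z|$, so $\bS(M,R)$ holds by induction, and $\bS(X,R)$ follows from Lemma \ref{basic}(b). Theorem \ref{products} now gives $\bS(L,Q)$. By Theorem \ref{up} there is a complete $\Gamma$-correspondence between $G$ and $\bN_G(Q)$. This subgroup is proper because $\bO_p(G)\le Z$, and Step 1 applies.

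\step{Step 4. We may assume that $D/Q$ is abelian.}
Otherwise let $D_1=Q[D,D]$ and $L_1=LD_1$. Then $Q<D_1<D$ and $D\cap L_1=D_1$. By Step 2, $L_1$ is a proper $\Gamma$-stable normal subgroup of $G$, and it contains $Z$. So $\bS(L_1,D_1)$ holds by induction. Theorem \ref{up} gives a complete $\Gamma$-correspondence between $G$ and $\bN_G(D_1)$. This subgroup is proper because $D_1\not\le Z$, and Step 1 applies.

\step{Final step.}
By Step 2, $LD$ is a $\Gamma$-stable normal subgroup of $G$. By Steps 3 and 4, Theorem \ref{dgn} applies to it. Theorem \ref{up}, with $LD$ in place of $L$, then gives a complete $\Gamma$-correspondence between $G$ and $\bN_G(D)$.
\end{proof}

Theorem A is the case $K=\Q_p$, in view of Lemma \ref{basic} and (C2).

\section{Cyclic Sylow subgroups}\label{cyc}

We use the following theorem of Rouquier \cite{Rou}; see \cite[Theorem 1.10 and its proof]{KL} for the form over unramified rings. Let $B$ be a block of a finite group $X$ over a large unramified extension of $\Z_p$, with cyclic defect group $P\neq1$. Assume that $M=\bN_X(P)$ is also the normalizer of the subgroup of order $p$ of $P$. As an $(X,M)$-bimodule, $B$ has a unique non-projective indecomposable summand $Y_B$. The head of $Y_B$ is multiplicity-free, and its simple summands are indexed by the edges of the Brauer tree. Mark a vertex $v_B$, which must be the exceptional vertex if there is one. Let $Q_B$ be the summand of a projective cover of $Y_B$ that belongs to the edges whose distance from $v_B$ has a certain parity, determined by $Y_B$ and $v_B$. Then $Q_B\rightarrow Y_B$ is a Rickard complex between $B$ and its Brauer correspondent.

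The way in which we extend this complex to $p'$-automorphisms follows \cite{Mar}.

\begin{thm}\label{cyclic}
Every non-abelian simple group $S$ with cyclic Sylow $p$-subgroups satisfies the inductive Turull condition for $p$.
\end{thm}

\begin{proof}
We may assume that $p$ divides $|S|$. Then $p$ is odd and does not divide the order of the Schur multiplier of $S$. Let $X$ be quasisimple with $X/\bZ(X)\cong S$, let $P$ be a Sylow $p$-subgroup of $X$, and put $M=\bN_X(P)$ and $\Gamma=\Aut(X)_P$. By Blau's theorem \cite{Bl}, distinct conjugates of $P$ intersect trivially. So every block of $X$ has defect group $1$ or $P$, and we only need to prove $\bS(X,P)$. The characters in the blocks with defect group $P$ all have $p'$-degree.

\step{Step 1. The group $\Out(S)$ has a normal $p$-complement.}
We use the classification; see \cite[Sections 2.5 and 6.1]{GLS}. If $S$ is alternating or sporadic, then $\Out(S)$ is a $2$-group. If $S$ is of Lie type, the order of the group of outer diagonal automorphisms divides that of the Schur multiplier, so it is prime to $p$. The quotient of $\Out(S)$ by this group is abelian, except in type $D_4$, where it is the direct product of a cyclic group and $\mathsf S_3$. In that case $p\ne3$, as the Sylow $3$-subgroups are not cyclic. The claim follows.

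\medskip
Let $\Gamma_1$ be the preimage in $\Gamma$ of the normal $p$-complement of $\Out(X)\le\Out(S)$. Let $\Delta$ be the quotient of $(X\times M)\rtimes\Gamma$ by the normal subgroup $\{(m,m)^{-1}c_m\mid m\in M\}$, and let $\Delta_1\nor\Delta$ be the image of $(X\times M)\rtimes\Gamma_1$. By Galois descent, a bimodule with an action of $A$ as in Definition \ref{def} is the same as a $\Q_p\Delta$-module. The group $\Delta/\Delta_1$ is a $p$-group. The image of $X\times M$ has $p'$-index in $\Delta_1$, and the kernel on $X\times M$ has $p'$-order.

\step{Step 2. A module for $\Delta_1$.}
Let $e\in\Z_pX$ be the sum of the blocks with defect group $P$. The stabilizer in $A$ of such a block $B$ acts on its Brauer tree, and fixes the exceptional vertex if there is one. If there is none, the two ends of an edge have degrees that are opposite and non-zero modulo $p$. So no edge is inverted, and again some vertex is fixed. We may therefore choose the vertices $v_B$ in an $A$-equivariant way.

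Write the $\Z_p\Delta_1$-lattice $Y=\Z_pXe$ as the sum of a projective lattice and a lattice $Y_0$ without projective summands. Heads, projective covers and the absence of projective summands are preserved by unramified extension of scalars, and by restriction to a normal subgroup of $p'$-index. So $Y_0$ becomes $\bigoplus_BY_B$. The simple summands of its head that are selected in Rouquier's theorem form an $A$-stable set. Hence they come from a $\Z_p\Delta_1$-submodule of the head of $Y_0$. Let $Q_0$ be its projective cover, and lift the inclusion to a map $Q_0\rightarrow Y_0$.

Let $V^+$ and $V^-$ be the cokernel and the kernel of this map after tensoring with $\Q_p$, and let $V_1=V^+\oplus V^-$. By Rouquier's theorem, the character of $V_1$ on $X\times M$ is $\sum_\chi\chi\times\overline{\Omega(\chi)}$ for a bijection $\Omega\colon\Irr_0(X|P)\rightarrow\Irr_0(M|P)$. In particular $V^+$ and $V^-$ have no common constituent. They are thus determined by the difference of the characters of $Y_0$ and $Q_0$, which is $\Delta$-invariant. So the character of $V_1$ is $\Delta$-invariant and multiplicity-free.

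\step{Step 3. The module $V_1$ extends to a $\Q_p\Delta$-module $V$.}
The group $X$ is perfect, and $[P,M]=P$ by the focal subgroup theorem. So $\Delta_1$ has no quotient of order $p$. Each irreducible constituent $\xi$ of the character of $V_1$ has $p'$-degree. By \cite[Corollary 8.16]{Is}, $\xi$ has a canonical extension $\hat\xi$ to its inertia group $\Delta_\xi$. The sum of the distinct characters $\hat\xi^\Delta$ extends the character of $V_1$, and it is $\Q_p$-valued.

The multiplicity of $\hat\xi^\Delta$ in the $\Q_p\Delta$-module induced from $V_1$ is $|\Delta:\Delta_\xi|$. So its Schur index over $\Q_p$ is a power of $p$. For odd $p$, all Schur indices of characters over $\Q_p$ divide $p-1$ (see \cite[Chapter 4]{Ya}). The index is therefore $1$, and $V$ exists.

\step{Final step. The congruences.}
Condition (C1) is clear. Let $\psi=\Omega(\chi)$, and let $x$, $f'$ and $f$ be as in (C3). Replacing these three by their $p'$-parts does not change the traces modulo $\fm$. So we may assume that $x$ has $p'$-order, and then $x\in\Gamma_1$. After scaling, $f'$ and $f$ define extensions $\tilde\psi$ of $\psi$ to $M\rtimes\langle x\rangle$ and $\tilde\chi$ of $\chi$ to $\widetilde X=X\rtimes\langle x\rangle$.

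The character of $Y$ differs from that of $V^+$ minus that of $V^-$ by a virtual projective character. We tensor over $M$ with a lattice affording $\tilde\psi$, and recall that the blocks of $X$ outside $e$ have defect zero. This gives
$$\tilde\psi^{\widetilde X}=\epsilon\tilde\chi+\Phi,$$
where $\Phi$ is a virtual projective character of $\widetilde X$, and $\epsilon=\pm1$ according as $\chi$ occurs in $V^+$ or in $V^-$. Since $x$ centralizes $P\ne1$, we have $\Phi(x)\equiv0$. Since $P$ fixes only one coset of $M$ in $X$, we have $\tilde\psi^{\widetilde X}(x)\equiv\tilde\psi(x)$. Thus $\tr f'\equiv\epsilon\tr f$.

In particular $\psi(1)\equiv\epsilon\chi(1)$. Also $r(\chi)\chi(1)=|X:P|\equiv|M:P|=r(\psi)\psi(1)$. Hence $r(\chi)\equiv\epsilon\,r(\psi)$, which proves (C2) and (C3).
\end{proof}

Every non-abelian simple section of a finite group is a section of one of its composition factors. So Theorem B follows from Theorem A and Theorem \ref{cyclic}.

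\end{document}
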